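\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\HS}{\mathbb R^N_+}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\diver}{div}

\begin{document}

\title[Liouville-type theorems in a half-space]{Liouville-type theorems in a half-space for elliptic equations with nonnegative nonlinearities and gradient terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive solutions of
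\[
-\Delta_m u=f(u,|\nabla u|)\ \ \text{in }\HS,\qquad u=0\ \ \text{on }\p\HS,
\]
which are bounded on finite strips. First, we prove that they depend only on $x_N$ when $m=2$ and $f=f(u)$ is any nonnegative locally Lipschitz function. This establishes the Berestycki--Caffarelli--Nirenberg conjecture for nonnegative nonlinearities in every dimension; it was known for $N\le 11$. Then we prove the same symmetry for all $m>1$ and a class of gradient nonlinearities which includes $u^q|\nabla u|^p$ with $m-1<p<m$, and $u^\alpha+u^q|\nabla u|^p$. No subcriticality is required. The main tool is a lower bound for $u_{x_N}/|\nabla u|$ which does not depend on $f$. As an application, we obtain a priori estimates and existence of solutions for Dirichlet problems in which the gradient term survives the blow-up.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our first aim is to classify the positive solutions of
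\begin{equation}\label{P}
\left\{\begin{array}{ll}
-\Delta_m u=f(u,|\nabla u|)&\text{in }\HS=\{x=(x',x_N):x_N>0\},\\
u=0&\text{on }\p\HS,
\end{array}\right.
\end{equation}
where $N\ge2$, $m>1$, $\Delta_mu=\diver(|\nabla u|^{m-2}\nabla u)$ and $f\ge0$. By a solution we mean a weak solution of class $C^1(\overline{\HS})$. We put $\Sigma_\la=\{0<x_N<\la\}$, and say that $u$ is \emph{bounded on finite strips} if it is bounded in each $\Sigma_\la$. Since the work of Gidas and Spruck \cite{GS}, problem \eqref{P} has been one of the two limit problems on which a priori estimates in bounded domains depend. We review what is known case by case.

In the semilinear case without gradient terms, the equation is
\begin{equation}\label{S}
-\Delta u=f(u)\ \ \text{in }\HS,\qquad u=0\ \ \text{on }\p\HS.
\end{equation}
Berestycki, Caffarelli and Nirenberg \cite{BCN1} showed that a bounded positive solution depends only on $x_N$ if $f(\sup u)\le0$. They conjectured that every bounded positive solution satisfies $f(\sup u)=0$, and hence is one-dimensional. In \cite{BCN2} they proved this for $N=2$, and for $N=3$ when $f(0)\ge0$. For $f\ge0$, Farina and Valdinoci \cite{FV} reached $N\le5$, and Dupaigne and Farina \cite{DF} reached $N\le11$. The usual approach, which goes back to Dancer \cite{Da}, is to study the limit of $u$ as $x_N\to\infty$. This limit is a stable solution in $\R^{N-1}$, and for $N\ge12$ such solutions need not be constant. Results valid in all dimensions have needed more structure. Chen, Lin and Zou \cite{CLZ} excluded bounded solutions for a class of convex $f$ containing all powers $u^\alpha$, $\alpha>1$. Dupaigne, Sirakov and Souplet \cite{DSS} excluded, for these powers, all monotone solutions and hence all solutions bounded on finite strips. See \cite{LS} for a recent extension to the Lane--Emden system.

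In the quasilinear case without gradient terms, Zou \cite{Z} proved nonexistence for power-like $f$ below the Sobolev exponent. Monotonicity and further Liouville theorems are due to Farina, Montoro and Sciunzi \cite{FMS1,FMS2}.

In the case with gradient terms, one-dimensional symmetry for $-\Delta u=|\nabla u|^p$ was proved by Porretta and V\'eron \cite{PV} for $1<p\le2$, and by Filippucci, Pucci and Souplet \cite{FPS} for $p>2$. Monotonicity for certain first-order terms and $1<m<2$ is found in \cite{FMRS}. The product nonlinearity $u^q|\nabla u|^p$ has been studied extensively in $\R^N$, see \cite{BGV,CHZ,Lu,WYZ}. Chang, Hu and Zhang \cite[Subsection 3.2]{CHZ} pointed out that their existence theory lacks a half-space theorem for $u^\alpha+u^q|\nabla u|^p$ when the two terms scale in the same way.

We begin with the semilinear equation.

\begin{thm}\label{thm1}
Let $N\ge2$ and let $f:[0,\infty)\to[0,\infty)$ be locally Lipschitz. Every positive solution of \eqref{S} which is bounded on finite strips depends only on $x_N$. If it is bounded, then $f(\sup u)=0$.
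\end{thm}

For the general problem we write $f=f(t,s)$ and assume the following.
\begin{itemize}
\item[(f1)] $f:[0,\infty)^2\to[0,\infty)$ is continuous. In $(0,\infty)^2$ it is locally Lipschitz, $f_s$ exists and is continuous, and $sf_s\le mf$.
\item[(f2)] Either $f(0,0)>0$, or $f(t,s)=o(t^{m-1}+s^{m-1})$ as $(t,s)\to(0,0)$.
\item[(f3)] $f=s^{p_0}h(t,s)$ with $p_0=0$ or $m-1<p_0<m$. The function $h$ is positive and continuous in $(0,\infty)\times[0,\infty)$, and Lipschitz in $t$ on compact subsets of this set. Moreover $sh_s\to0$ as $s\to0$, locally uniformly in $t>0$.
\end{itemize}

\begin{thm}\label{thm2}
Let $N\ge2$, $m>1$, and assume {\rm(f1)--(f3)}. Every positive solution of \eqref{P} which is bounded on finite strips depends only on $x_N$. If it is bounded, then $f(\sup u,0)=0$.
\end{thm}

\begin{cor}\label{cor}
Let $N\ge2$, $m>1$, $q\ge0$, and consider positive solutions of \eqref{P} which are bounded on finite strips.

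{\rm(i)} If $f=at^\alpha+bt^qs^p$ with $a>0$, $b\ge0$, $\alpha>m-1$, $0<p\le m$ and $p+q>m-1$, there are no such solutions.

{\rm(ii)} If $f=t^qs^p$ with $m-1<p<m$, they are exactly the functions $u=u_\ell(x_N)$, $\ell>0$, defined by
\[
x_N=\int_0^{u_\ell}\Big[\frac{m-p}{(m-1)(q+1)}\big(\ell^{q+1}-t^{q+1}\big)\Big]^{-\frac1{m-p}}dt .
\]
\end{cor}

\begin{rem}
(i) These results involve no critical exponent and no restriction on $N$, and $f$ need not be convex or monotone in $u$. To our knowledge, Theorem \ref{thm1} is new for $N\ge12$ even for bounded solutions. Monotonicity of $u$ is part of the conclusion in both theorems.

(ii) We do not settle the conjecture of \cite{BCN1} for nonlinearities which change sign. The pure product $t^qs^p$ with $0<p\le m-1$ is not covered either.
\end{rem}

The proofs do not use the limit as $x_N\to\infty$. They rest on two arguments.

First, we estimate the direction of the gradient. We show that if $u_{x_N}\ge0$ in $\Sigma_\la$, then
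\begin{equation}\label{key}
\Psi\Big(\frac{u_{x_N}}{|\nabla u|}\Big)\ge\Psi(1)\Big(1-\frac{x_N}{\la}\Big)\quad\text{in }\Sigma_\la\cap\{\nabla u\ne0\},\qquad \Psi(\theta)=1-e^{-K\theta},
\end{equation}
where $K$ depends only on $N$ and $m$. Letting $\la\to\infty$ gives the symmetry. The reason for \eqref{key} is that $\theta=u_{x_N}/|\nabla u|$ is a supersolution of an elliptic equation in which $f$ appears only through a drift in the direction $-\nabla u$. This drift points downwards because $sf_s\le mf$ and $u_{x_N}\ge0$. For $m=2$ the equation for $\theta$ is a known relative of the identity of Sternberg and Zumbrun \cite{StZ}. Quotients of derivatives of $u$ are also central in \cite{BCN2,DSS}, and our use of the height $x_N$ was suggested by Korevaar's gradient estimate for minimal graphs \cite{Ko}.

Second, for $m\ne2$ we must move planes in the presence of critical points, where no strong comparison principle is available. Here \eqref{key} is used at each position of the plane to exclude regions of local symmetry, in the spirit of \cite{DS}. The remaining contact points are treated with a translation argument of Barles and Busca \cite{BB}.

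Our second aim is the Dirichlet problem
\begin{equation}\label{D}
\left\{\begin{array}{ll}
-\Delta_mu=a(x)u^\alpha+b(x)u^q|\nabla u|^p&\text{in }\Omega,\\
u=0&\text{on }\p\Omega,
\end{array}\right.
\end{equation}
in a smooth bounded domain. The existence theorem of \cite{CHZ} requires $\alpha>\frac{p+mq}{m-p}$, so that the gradient term disappears after blow-up. We treat the case of equality.

\begin{thm}\label{thm3}
Let $1<m<N$, $0<p<m$, $q\ge0$ and $\alpha=\frac{p+mq}{m-p}>m-1$. Let $a,b\in C(\overline\Omega)$ with $a>0$ and $b\ge0$. Assume that, for each $x_0\in\overline\Omega$, the equation
\begin{equation}\label{E}
-\Delta_mv=a(x_0)v^\alpha+b(x_0)v^q|\nabla v|^p
\end{equation}
has no bounded positive solution in $\R^N$. Then the positive solutions of \eqref{D} are bounded in $C^1(\overline\Omega)$, and at least one exists.
\end{thm}

\begin{rem}
(i) The assumption on \eqref{E} holds if $q(N-m)+p(N-1)\le N(m-1)$. Indeed, this inequality means $\alpha\le\frac{N(m-1)}{N-m}$, and then even $-\Delta_mv\ge a(x_0)v^\alpha$ has no positive solution in $\R^N$, see \cite{SZ}.

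(ii) In \cite{CHZ} the coefficient of the product term is only required to lie between two positive constants. We need it to be a continuous function of $x$.
\end{rem}

Section 2 contains the proofs of \eqref{key}, Theorems \ref{thm1} and \ref{thm2}, and Corollary \ref{cor}. Theorem \ref{thm3} is proved in Section 3.

\section{Liouville-type theorems}

Throughout this section, $u$ is a positive solution of \eqref{P} which is bounded on finite strips, under the assumptions of either Theorem \ref{thm1} or Theorem \ref{thm2}. In both cases (f1) holds. Subscripts $1,\dots,N$ denote partial derivatives of scalar functions and components of vectors.

\subsection{Preliminaries}
We use the following known results.
\begin{itemize}
\item[(R1)] \cite{Li} A bounded weak solution of an equation with $|\Delta_mv|\le C(1+|\nabla v|^m)$ satisfies local $C^{1,\beta}$ estimates, up to any smooth part of the boundary on which it vanishes.
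\item[(R2)] \cite{Va} If $v\in C^1$, $v\ge0$ and $-\Delta_mv\ge0$ in a domain, then $v\equiv0$ or $v>0$. In the second case Hopf's boundary lemma holds.
\item[(R3)] \cite{Tr} Let $w\ge0$. If $|\Delta_mw|\le C(w^{m-1}+|\nabla w|^{m-1})$, then $w$ satisfies Harnack's inequality. The upper bound for $-\Delta_mw$ alone gives a local bound for $\sup w$ by the $L^r$ mean of $w$, for any $r>0$ after the usual interpolation. The lower bound alone implies that $w$ vanishes near any interior zero.
\item[(R4)] \cite{CM} If $\Delta_mv\in L^\infty_{loc}$, then $|\nabla v|^{m-2}\nabla v\in W^{1,2}_{loc}$.
\end{itemize}
Near a point where $v>0$ and $\nabla v\ne0$, the equation in \eqref{P} is uniformly elliptic with locally Lipschitz data. By the Schauder and $L^r$ estimates \cite{GT}, a solution $v$ belongs there to $C^{2,\beta}\cap W^{3,r}$ for all $r<\infty$.

By (f1) we have $f(t,s)\le f(t,1)s^m$ for $s\ge1$. Hence (R1) shows that $u$ is bounded in $C^{1,\beta}$ on every finite strip. Let $\cT$ be the closure in $C^1_{loc}(\overline{\HS})$ of the set of translates $u(\cdot+z)$, $z\in\p\HS$. This set is compact and invariant under horizontal translations. Its elements are nonnegative solutions of \eqref{P} with the same bounds as $u$ on strips. By (R2), each $v\in\cT\setminus\{0\}$ is positive and satisfies $v_N>0$ on $\p\HS$.

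The first lemma, needed only for Theorem \ref{thm2}, describes the region where the solution is small.

\begin{lem}\label{small}
Assume {\rm(f1)} and {\rm(f2)}. Given $R>0$ and $\eta\in(0,1)$, there is $\delta>0$ with the following property. If $v\in\cT\setminus\{0\}$, $x\in\Sigma_R$ and $v(x)<\delta$, then $v_N>(1-\eta)|\nabla v|$ on the segment from $(x',0)$ to $x$.
\end{lem}

\begin{proof}
Otherwise, after translations, there are $v^n\in\cT\setminus\{0\}$ and $t_n\in(0,R)$ such that $v^n(t_ne_N)\to0$ and the inequality fails somewhere on $[0,t_ne_N]$. We may assume $v^n\to v\in\cT$. If $v\ne0$, then $t_n\to0$, and $\nabla v(0)=v_N(0)e_N$ with $v_N(0)>0$ gives a contradiction.

Suppose $v=0$. Then $f(0,0)=0$. By (f2), the functions $w^n=v^n/v^n(e_N)$ satisfy
\[
0\le-\Delta_mw^n\le\e_n\big((w^n)^{m-1}+|\nabla w^n|^{m-1}\big),
\]
where $\e_n\to0$ on each half-ball $B_\rho^+$. Harnack's inequality along chains of balls gives $w^n(x)\le C(\rho/x_N)^{k}\,w^n(\rho e_N)$ in $B_{2\rho}^+$ for some $k>0$. Extend $w^n$ by zero, which preserves the upper bound for $-\Delta_mw^n$, and use (R3) with $r<1/k$. We obtain
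\begin{equation}\label{carl}
\sup_{B_\rho^+}w^n\le Cw^n(\rho e_N).
\end{equation}
The right side is bounded in $n$ by Harnack's inequality. By (R1), a subsequence converges in $C^1_{loc}(\overline{\HS})$ to an $m$-harmonic function $w\ge0$ with $w=0$ on $\p\HS$ and $w(e_N)=1$.

By scaling, \eqref{carl} holds for $w$ with $C$ independent of $\rho$. Harnack's inequality and comparison with a radial $m$-harmonic function in $\{\rho/2<|x-\rho e_N|<\rho\}$ give $w(e_N)\ge c\,w(\rho e_N)/\rho$ for $\rho\ge2$. Thus the odd extension of $w$ is $m$-harmonic in $\R^N$ and grows at most linearly. The scaled estimate (R1) gives $[\nabla w]_{C^\beta(B_\rho)}\le C\rho^{-\beta}$ for large $\rho$, so $w=x_N$. Then $\nabla w^n\to e_N$ uniformly on $[0,Re_N]$, a contradiction.
\end{proof}

\subsection{An estimate for the direction of the gradient}
Let $v$ be a positive solution. On the set $\{\nabla v\ne0\}$ we put
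\begin{gather*}
s=|\nabla v|,\qquad\nu=\frac{\nabla v}s,\qquad\theta=\nu_N,\qquad H=\diver\nu,\qquad\tau=(\nu\cdot\nabla)\nu,\\
A=I+(m-2)\nu\otimes\nu,\qquad|\xi|_A^2=A\xi\cdot\xi,\qquad Q=\sum_{k}|\nabla\nu_k|_A^2 .
\end{gather*}
We write $\p_\nu=\nu\cdot\nabla$. With $g(t,s)=s^{2-m}f(t,s)$, the equation reads
\begin{equation}\label{nd}
A:D^2v=-g(v,s).
\end{equation}
Define
\[
\cM=A:D^2+\big[2(m-1)\tau-(2H+\gamma)\nu\big]\cdot\nabla,\qquad\gamma=\frac{2g}s-g_s=\frac{mf-sf_s}{s^{m-1}} .
\]
The coefficients of $\cM$ are continuous, and $\gamma\ge0$ by (f1).

\begin{lem}\label{ident}
Almost everywhere in $\{\nabla v\ne0\}$ we have
\begin{align}
\cM\theta&=-Q\theta,\label{i1}\\
\cM\log s&=Q+|\nabla\log s|_A^2-g_t,\label{i2}\\
\cM x_N&=2(m-1)\p_\nu\theta-(2H+\gamma)\theta,\label{i3}\\
g/s&=-(m-1)\p_\nu\log s-H.\label{i4}
\end{align}
\end{lem}

\begin{proof}
We have
\[
\nabla s=D^2v\,\nu=s\tau+(\p_\nu s)\nu,\qquad s\,\p_k\nu=(I-\nu\otimes\nu)\nabla v_k,\qquad \Delta v=\p_\nu s+sH .
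\]
Hence $A:D^2v=(m-1)\p_\nu s+sH$, which gives \eqref{i4}. It follows that
\begin{equation}\label{As}
A\nabla\log s=\tau-(H+g/s)\nu .
\end{equation}
The function $g(v,s)$ is locally Lipschitz. Since $g_s$ is continuous and $\nabla v\ne0$, at each point where $g(v,s)$ is differentiable the derivative $g_t(v,s)$ exists and the chain rule holds. We differentiate \eqref{nd} in $x_k$, using $\p_k\nu\cdot\nabla s=\tau\cdot\nabla v_k$ and $\p_ks=\p_\nu v_k$. This gives
\[
\cL v_k=-g_tv_k,\qquad\text{where }\ \cL=A:D^2+\big[2(m-2)\tau+g_s\nu\big]\cdot\nabla .
\]
Substituting $v_k=s\nu_k$, we get
\begin{equation}\label{snu}
\nu_k\cL s+s\cL\nu_k+2A\nabla s\cdot\nabla\nu_k=-g_ts\nu_k .
\end{equation}
Since $|\nu|=1$, we have $\sum_k\nu_k\nabla\nu_k=0$ and $\sum_k\nu_k\cL\nu_k=-Q$. Multiplying \eqref{snu} by $\nu_k$ and summing, we find
\begin{equation}\label{Ls}
\cL s=s(Q-g_t).
\end{equation}
By \eqref{As}, $\cM=\cL+2A\nabla\log s\cdot\nabla$. Now \eqref{snu} with $k=N$ and \eqref{Ls} give \eqref{i1}, while \eqref{Ls} gives \eqref{i2}. Finally, \eqref{i3} follows from $\tau_N=\p_\nu\theta$.
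\end{proof}

We fix the constants
\[
c_0=\min\{1,m-1\},\qquad C_1=m+\frac N{c_0},\qquad K=\frac{m+2C_1+4}{c_0},
\]
and let $\Psi(\theta)=1-e^{-K\theta}$. Note that $|\xi|_A^2\ge c_0|\xi|^2$ and $H^2\le NQ/c_0$.

\begin{prop}\label{cone}
If $u_N\ge0$ in $\Sigma_\la$, then \eqref{key} holds. In particular,
\begin{equation}\label{lip}
v_N\ge\frac{\Psi(1)}K\Big(1-\frac{x_N}\la\Big)|\nabla v|\quad\text{in }\Sigma_\la\quad\text{for all }v\in\cT .
\end{equation}
\end{prop}

\begin{proof}
Inequality \eqref{lip} follows from \eqref{key} and $\Psi(\theta)\le K\theta$, by passing to limits of translates. To prove \eqref{key}, put $\e=\Psi(1)/\la$ and $S=\sup_{\Sigma_\la}|\nabla u|$. For $v\in\cT$ and $\kappa>0$, consider
\[
Z=\Psi(\theta)+\e x_N+\kappa\log\frac Ss\qquad\text{in }\Sigma_\la\cap\{\nabla v\ne0\}.
\]
Here $0\le\theta\le1$, and all three terms are nonnegative. Suppose that \eqref{key} fails at some point. Then there is $\eta>0$ such that, for all small $\kappa$, the infimum of $Z$ over all $v$ and $x$ is at most $\Psi(1)-\eta$.

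\textbf{Step 1.} The infimum is attained at an interior point.

Along a minimizing sequence, $s$ stays away from zero because of the last term of $Z$. By translation invariance and compactness of $\cT$, the infimum is attained at some $v\in\cT$ and $\bar x\in\overline{\Sigma_\la}$ with $\nabla v(\bar x)\ne0$. At this point
\begin{equation}\label{loc}
\Psi(\theta)\le\Psi(1)-\eta,\qquad\e\bar x_N\le\Psi(1)-\eta .
\end{equation}
Since $\theta=1$ on $\p\HS$, we conclude that $0<\bar x_N<\la$.

Moreover, there is $L$, independent of $\kappa$, such that
\begin{equation}\label{gt}
|g_t(v,s)|\le L(1+g(v,s))\quad\text{a.e. near }\bar x .
\end{equation}
In the setting of Theorem \ref{thm1} we have $g=f(t)$, and \eqref{gt} holds because $v$ is bounded in $\Sigma_\la$. In the setting of Theorem \ref{thm2}, Lemma \ref{small} and \eqref{loc} give $v(\bar x)\ge\delta$ with $\delta>0$ independent of $\kappa$. Then (f3) gives $|g_t|\le Lg$.

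\textbf{Step 2.} A differential inequality for $Z$.

Let $P=\Psi(\theta)$ and $\psi=\Psi'(\theta)\in[Ke^{-K},K]$. Then $\nabla P=\psi\nabla\theta$ and $\Psi''(\theta)=-K\psi$. By Lemma \ref{ident},
\begin{align*}
\cM Z={}&-\frac K\psi|\nabla P|_A^2-\psi Q\theta+\frac{2(m-1)\e}\psi\p_\nu P-2\e H\theta-\e\gamma\theta\\
&-\kappa\big(Q+|\nabla\log s|_A^2-g_t\big).
\end{align*}
We discard the term $-\e\gamma\theta\le0$. Young's inequality and $0\le\theta\le1$ give
\[
2\e|H|\theta\le\psi Q\theta+\frac{N\e^2}{c_0\psi},\qquad2(m-1)\e|\nabla P|\le m\big(\e^2+|\nabla P|^2\big).
\]
By the choice of $K$, it follows that
\begin{equation}\label{MZ}
\psi\cM Z\le-(2C_1+4)|\nabla P|^2+C_1\e^2-\kappa\psi\big(Q+c_0|\nabla\log s|^2-g_t\big).
\end{equation}

\textbf{Step 3.} The contradiction.

From $\nabla Z=\nabla P+\e e_N-\kappa\nabla\log s$ we obtain
\[
|\nabla P|^2\ge\tfrac12|\e e_N-\nabla Z|^2-\kappa^2|\nabla\log s|^2 .
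\]
The function $\nabla Z$ is continuous and vanishes at $\bar x$. Hence, near $\bar x$,
\[
(2C_1+4)|\nabla P|^2\ge(C_1+1)\e^2-(2C_1+4)\kappa^2|\nabla\log s|^2 .
\]
Take $\kappa\le c_0Ke^{-K}/(4C_1+8)$. Then \eqref{MZ} yields
\[
\psi\cM Z\le-\e^2+\kappa\psi\Big(g_t-Q-\frac{c_0}2|\nabla\log s|^2\Big).
\]
By \eqref{i4}, $Q+\frac{c_0}2|\nabla\log s|^2\ge c_1g^2/s^2\ge c_1g^2/S^2$ with $c_1=c_1(N,m)>0$. By \eqref{gt}, the last bracket is therefore at most $C_2=L+L^2S^2/(4c_1)$, which does not depend on $\kappa$. For small $\kappa$ we get
\[
\psi\cM Z\le-\e^2+\kappa KC_2<0\quad\text{a.e. near }\bar x .
\]
But $Z\in W^{2,N}$ has a local minimum at $\bar x$. This contradicts the strong maximum principle \cite[Theorem 9.6]{GT}.
\end{proof}

\subsection{The case $m=2$ without gradient terms}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $f$ is locally Lipschitz and $f(0)\ge0$, every positive solution of \eqref{S} which is bounded on finite strips satisfies $u_N>0$, see \cite{BCN2,Fa}. Thus \eqref{key} holds for every $\la$. Letting $\la\to\infty$, we find $u_N=|\nabla u|$ wherever $\nabla u\ne0$. Hence $u=u(x_N)$.

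This function is positive and concave on $(0,\infty)$, so $u'\ge0$. If $u$ is bounded, then $u'\to0$ and $u''\to-f(\sup u)$ at infinity. Therefore $f(\sup u)=0$.
\end{proof}

\subsection{The case $m>1$ with gradient terms}
It remains to prove monotonicity in the setting of Theorem \ref{thm2}. We write $x^\la=(x',2\la-x_N)$ and $v^\la(x)=v(x^\la)$.

\begin{prop}\label{mono}
Assume {\rm(f1)--(f3)}. Then $u_N\ge0$ in $\HS$.
\end{prop}

\begin{proof}
Let
\[
\la_0=\sup\{\la>0:\ u\le u^\mu\text{ in }\Sigma_\mu\text{ for all }0<\mu\le\la\}.
\]
Since $u\le Cx_N$ in $\Sigma_1$, Lemma \ref{small} shows that $u_N>0$ in a thin strip, so $\la_0>0$. The inequalities defining $\la_0$ imply $u_N\ge0$ in $\Sigma_{\la_0}$. We assume that $\la_0<\infty$ and derive a contradiction.

Every $v\in\cT$ satisfies $v\le v^{\la_0}$ in $\Sigma_{\la_0}$, as well as \eqref{lip} with $\la=\la_0$. Put $R=2\la_0+3$ and $T=\sup_{\Sigma_R}u$, and let $\delta\in(0,T)$ be given by Lemma \ref{small} with $\eta=1/2$. For $v\in\cT\setminus\{0\}$, $\la\le\la_0+1$ and $x\in\Sigma_\la$, that lemma shows that
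\begin{equation}\label{big}
v(x)\ge v^\la(x)\quad\Longrightarrow\quad v^\la(x)\ge\delta .
\end{equation}

\textbf{Step 1.} If $v\in\cT$, $x\in\Sigma_{\la_0}$ and $v(x)=v^{\la_0}(x)$, then $\nabla v(x)=0$.

Suppose not, and let $\cC$ be the component of $\Sigma_{\la_0}\cap\{\nabla v\ne0\}$ containing $x$. At a point of $\cC$ where $v=v^{\la_0}$, the two gradients are equal and nonzero. Near such a point, $v^{\la_0}-v\ge0$ solves a linear uniformly elliptic equation with bounded coefficients, and so it vanishes. By connectedness, $v=v^{\la_0}$ in $\cC$. Then \eqref{big} gives $v\ge\delta$ in $\cC$, so $\cC$ lies at a positive distance from $\p\HS$.

The field $V=|\nabla v|^{m-2}\nabla v$ is continuous, belongs to $W^{1,2}_{loc}$ by (R4), and vanishes on $\p\cC\cap\Sigma_{\la_0}$. Approximating $V1_{\cC}$ by $(1-\e/|V|)^+V1_{\cC}$, we see that
\[
\diver(V1_{\cC})=-f(v,|\nabla v|)1_{\cC}\le0\quad\text{in }\Sigma_{\la_0}.
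\]
Choose $\mu\in(x_N,\la_0)$. By \eqref{lip} there is $B$ such that $|V|<BV_N$ in $\cC\cap\Sigma_\mu$. We test with $\zeta(y)=e^{-|y'|}(e^{-By_N}-e^{-B\mu})^+$. This is allowed because $V$ and $f(v,|\nabla v|)$ are bounded in $\Sigma_\mu$, and $\cC$ stays away from $\p\HS$. We obtain the contradiction
\[
0\le\int_{\cC}V\cdot\nabla\zeta\le\int_{\cC\cap\Sigma_\mu}e^{-|y'|-By_N}\big(|V|-BV_N\big)\,dy<0 .
\]

\textbf{Step 2.} A change of unknown.

Let $G(t)=\int_0^te^{-kr}dr$, with $k\in\R$ to be chosen. If $v$ is a solution, then
\begin{gather*}
-\Delta_mG(v)=\tilde f\big(v,|\nabla G(v)|\big),\\
\tilde f(t,\sigma)=e^{-(m-1)kt}\big[f(t,s)+(m-1)ks^m\big],\qquad s=e^{kt}\sigma .
\end{gather*}
For fixed $\sigma>0$ and almost every $t$, (f3) gives
\[
\p_t\tilde f=e^{-(m-1)kt}s^{p_0}\Big[h_t-k(m-1-p_0)h+ksh_s+(m-1)k^2s^{m-p_0}\Big].
\]
Recall that $p_0\ne m-1$ and $p_0<m$. Take $k$ with the sign of $m-1-p_0$ and with $|k|$ large, and then take $\sigma_0>0$ small. We obtain that
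\begin{equation}\label{dec}
t\mapsto\tilde f(t,\sigma)\ \text{ is strictly decreasing on }[\delta/2,T]\ \text{ for }0<\sigma\le\sigma_0 .
\end{equation}

For $\la_0<\la<\la_0+1$ and $|y|<\min\{\la_0,1\}$, define
\[
M_\la(y)=\max\big\{G(v(x))-G(v^\la(x+y)):\ v\in\cT,\ x\in\overline{\Sigma_\la}\big\}.
\]
The maximum is attained, since by translation we may take $x'=0$. The function $M_\la$ is continuous. By the definition of $\la_0$, there are $\la_n\downarrow\la_0$ with $M_n:=M_{\la_n}(0)>0$. The uniform Lipschitz bound gives $M_n\to0$. By \eqref{big}, every maximizer $(v,x)$ for $M_n$ satisfies
\begin{equation}\label{mx}
x\in\Sigma_{\la_n},\qquad v(x)>v^{\la_n}(x)\ge\delta .
\end{equation}

\textbf{Step 3.} For some $n$, every maximizer for $M_n$ satisfies $|\nabla G(v)(x)|<\sigma_0$.

Otherwise there are maximizers $(v^n,x^n)$, with $x^n$ on the $x_N$-axis, such that $|\nabla G(v^n)(x^n)|\ge\sigma_0$. At $x^n$ the gradients of $G(v^n)$ and $G((v^n)^{\la_n})$ coincide. Passing to a subsequence, we have $(v^n,x^n)\to(v,\bar x)$ with
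\[
v(\bar x)=v^{\la_0}(\bar x)\ge\delta,\qquad\nabla v(\bar x)=\nabla v^{\la_0}(\bar x)\ne0 .
\]
Step 1 shows that $\bar x_N=\la_0$. In a fixed ball centered at $\bar x$, the function
\[
W^n=G(v^n)-G\big((v^n)^{\la_n}\big)
\]
solves a linear elliptic equation whose ellipticity constants and coefficients are bounded uniformly in $n$. It vanishes on $\{x_N=\la_n\}$, and is at most $M_n$ below this plane. The standard boundary barrier gives
\[
M_n=W^n(x^n)\le CM_n(\la_n-x^n_N).
\]
This is impossible for large $n$, because $\la_n-x^n_N\to0$.

\textbf{Step 4.} Conclusion.

Fix $\la=\la_n$ as in Step 3, and write $M=M_\la$. By compactness and \eqref{mx}, there is $r>0$ such that, for $|y|<r$, every maximizer $(v,x)$ for $M(y)$ satisfies
\[
x\in\Sigma_\la,\qquad v(x)>v^\la(x+y)>\delta/2,\qquad|\nabla G(v)(x)|<\sigma_0 .
\]
At such a maximizer, $\nabla G(v)(x)=\nabla G(v^\la)(x+y)=:\xi$. Suppose $\xi\ne0$. Then both functions are $C^2$ near the respective points, and $D^2G(v)(x)\le D^2G(v^\la)(x+y)$. Hence
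\[
\tilde f(v(x),|\xi|)\ge\tilde f(v^\la(x+y),|\xi|),
\]
contrary to \eqref{dec}. So $\xi=0$.

Using the same pair $(v,x)$ as a competitor for $M(y+z)$, we get $M(y+z)\ge M(y)-o(|z|)$ as $z\to0$. Thus all lower Dini derivatives of the continuous function $M$ are nonnegative, in every direction and at every point of $B_r$. Therefore $M$ is constant in $B_r$.

Now let $(v,x)$ be any maximizer for $M(0)$. For small $y$, the pairs $(v,x)$ and $(v,x-y)$ are competitors for $M(y)=M(0)$. This gives
\[
v^\la(x+y)\ge v^\la(x),\qquad v(x-y)\le v(x).
\]
So $v$ has a local minimum at $x^\la$ and a local maximum at $x$. By (R2), $v$ is constant near $x^\la$. If $p_0=0$, this contradicts $f(t,0)>0$ for $t>0$.

If $p_0>m-1$, then $|\Delta_mv|\le C|\nabla v|^{m-1}$ near $x$. By (R3), applied to $v(x)-v$, the function $v$ is constant near $x$ as well. Hence the set $\{G(v)-G(v^\la)=M(0)\}$ is nonempty, open and closed in $\Sigma_\la$. It is then all of $\Sigma_\la$, which is impossible because $M(0)>0$ and $v=v^\la$ on $\{x_N=\la\}$.
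\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Propositions \ref{mono} and \ref{cone}, inequality \eqref{key} holds for every $\la$. Letting $\la\to\infty$ gives $u=u(x_N)$. This function satisfies
\begin{equation}\label{ode}
u'\ge0,\qquad\big((u')^{m-1}\big)'=-f(u,u')\le0 .
\end{equation}
If $u$ is bounded, then $u'\to0$ at infinity, and \eqref{ode} forces $f(\sup u,0)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Conditions (f1)--(f3) hold with $p_0=0$ in (i) and with $p_0=p$ in (ii). So $u$ satisfies \eqref{ode}.

In (i) we have $((u')^{m-1})'\le-a\,u(1)^\alpha$ for $x_N\ge1$, which contradicts $u'\ge0$.

In (ii) we have $u'(0)>0$ by (R2). As long as $u'>0$, integration of \eqref{ode} gives
\[
\frac{m-1}{m-p}(u')^{m-p}=\frac{\ell^{q+1}-u^{q+1}}{q+1}
\]
for some $\ell>0$. Since $m-p<1$, the integral in the statement diverges at $t=\ell$. Hence $u<\ell$ and $u'>0$ everywhere, and $u=u_\ell$. Conversely, each $u_\ell$ is a bounded positive solution.
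\end{proof}

\section{Applications}

In this section the assumptions of Theorem \ref{thm3} are in force. The relation $\alpha=\frac{p+mq}{m-p}$ is equivalent to
\begin{equation}\label{sc}
(m-p)(\alpha-m+1)=m(p+q-m+1).
\end{equation}
In particular, $p+q>m-1$. Put $F(x,t,\xi)=a(x)t^\alpha+b(x)t^q|\xi|^p$, and for $\la\ge0$ consider
\begin{equation}\label{Dl}
-\Delta_mu=F(x,u,\nabla u)+\la\ \ \text{in }\Omega,\qquad u=0\ \ \text{on }\p\Omega .
\end{equation}

\subsection{A priori estimates}

\begin{prop}\label{apr}
There are $\la_*,C>0$ such that every positive solution $u\in C^1(\overline\Omega)$ of \eqref{Dl} satisfies $\la<\la_*$ and $\|u\|_{C^1(\overline\Omega)}\le C$.
\end{prop}

\begin{proof}
Fix $0\le\phi\in C_c^\infty(\Omega)$ with $\int\phi^m=1$. Testing \eqref{Dl} with $\phi^m/u^{m-1}$ and using Young's inequality, we get
\[
\inf_{t>0}\frac{(\min a)\,t^\alpha+\la}{t^{m-1}}\le\int_\Omega|\nabla\phi|^m .
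\]
The left side tends to infinity with $\la$, because $\alpha>m-1$. This gives $\la_*$.

By (R1), it remains to bound $\max u$. Suppose that $u^n$ are positive solutions with parameters $\la_n<\la_*$ and $S_n=\max u^n=u^n(x^n)\to\infty$. We may assume $x^n\to x_0\in\overline\Omega$. Let
\[
r_n=S_n^{-(\alpha-m+1)/m},\qquad v^n(y)=S_n^{-1}u^n(x^n+r_ny).
\]
Then $0\le v^n\le v^n(0)=1$, and by \eqref{sc},
\[
-\Delta_mv^n=F(x^n+r_ny,v^n,\nabla v^n)+\la_nS_n^{-\alpha}.
\]
By (R1), the functions $v^n$ are bounded in $C^{1,\beta}$ up to the boundary of the rescaled domains. In particular, $d_n=\operatorname{dist}(x^n,\p\Omega)/r_n$ stays away from zero.

If $d_n\to\infty$ along a subsequence, we obtain in the limit a bounded solution of \eqref{E} in $\R^N$. It is positive by (R2), contrary to our assumption. If $d_n$ is bounded, we obtain a bounded positive solution of \eqref{E} in a half-space, vanishing on the boundary. This contradicts Corollary \ref{cor}(i).
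\end{proof}

\subsection{Existence of positive weak solutions}
The last step is the usual degree argument, as in \cite{CHZ}.

\begin{proof}[Proof of Theorem \ref{thm3}]
The bound is Proposition \ref{apr} with $\la=0$. Let $X$ be the cone of nonnegative functions in $C^1(\overline\Omega)$ which vanish on $\p\Omega$. For $u\in X$ and $\la\ge0$, let $\Phi_\la(u)\in X$ be the solution $w$ of
\[
-\Delta_mw=F(x,u,\nabla u)+\la\ \ \text{in }\Omega,\qquad w=0\ \ \text{on }\p\Omega .
\]
By comparison and (R1), the map $(\la,u)\mapsto\Phi_\la(u)$ is continuous and compact. By (R2), its nonzero fixed points are positive solutions of \eqref{Dl}.

The homogeneity of $\Delta_m$, together with $\alpha>m-1$ and $p+q>m-1$, gives
\[
\|\Phi_0(u)\|_{C^1}\le C\|F(\cdot,u,\nabla u)\|_\infty^{1/(m-1)}=o(\|u\|_{C^1})\quad\text{as }\|u\|_{C^1}\to0 .
\]
Hence the fixed point index of $\Phi_0$ relative to $X$ (see \cite{Am}) equals $1$ on small balls. By Proposition \ref{apr}, the maps $\Phi_\la$, $0\le\la\le\la_*$, have no fixed point on the boundary of a large ball, and $\Phi_{\la_*}$ has none at all. So the index of $\Phi_0$ on that ball equals $0$. Therefore $\Phi_0$ has a nonzero fixed point, which is a positive solution of \eqref{D}.
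\end{proof}

\begin{thebibliography}{99}

\bibitem{Am} H. Amann, Fixed point equations and nonlinear eigenvalue problems in ordered Banach spaces, SIAM Rev. 18 (1976), 620--709.

\bibitem{BB} G. Barles and J. Busca, Existence and comparison results for fully nonlinear degenerate elliptic equations without zeroth-order term, Comm. Partial Differential Equations 26 (2001), 2323--2337.

\bibitem{BCN1} H. Berestycki, L. Caffarelli and L. Nirenberg, Symmetry for elliptic equations in a half space, in: Boundary Value Problems for Partial Differential Equations and Applications, Masson, Paris, 1993, 27--42.

\bibitem{BCN2} H. Berestycki, L. Caffarelli and L. Nirenberg, Further qualitative properties for elliptic equations in unbounded domains, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 25 (1997), 69--94.

\bibitem{BGV} M.-F. Bidaut-V\'eron, M. Garc\'ia-Huidobro and L. V\'eron, Estimates of solutions of elliptic equations with a source reaction term involving the product of the function and its gradient, Duke Math. J. 168 (2019), 1487--1537.

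\bibitem{CHZ} C. Chang, B. Hu and Z. Zhang, Liouville-type theorems and existence of solutions for quasilinear elliptic equations with nonlinear gradient terms, arXiv:2008.07211.

\bibitem{CLZ} Z. Chen, C.-S. Lin and W. Zou, Monotonicity and nonexistence results to cooperative systems in the half space, J. Funct. Anal. 266 (2014), 1088--1105.

\bibitem{CM} A. Cianchi and V. Maz'ya, Second-order two-sided estimates in nonlinear elliptic problems, Arch. Ration. Mech. Anal. 229 (2018), 569--599.

\bibitem{DS} L. Damascelli and B. Sciunzi, Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations, J. Differential Equations 206 (2004), 483--515.

\bibitem{Da} E. N. Dancer, Some notes on the method of moving planes, Bull. Austral. Math. Soc. 46 (1992), 425--434.

\bibitem{DF} L. Dupaigne and A. Farina, Classification and Liouville-type theorems for semilinear elliptic equations in unbounded domains, Anal. PDE 15 (2022), 551--566.

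\bibitem{DSS} L. Dupaigne, B. Sirakov and Ph. Souplet, A Liouville-type theorem for the Lane--Emden equation in a half-space, Int. Math. Res. Not. (2022), 9024--9043.

\bibitem{Fa} A. Farina, Some results about semilinear elliptic problems on half-spaces, Math. Eng. 2 (2020), 709--721.

\bibitem{FMRS} A. Farina, L. Montoro, G. Riey and B. Sciunzi, Monotonicity of solutions to quasilinear problems with a first-order term in half-spaces, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015), 1--22.

\bibitem{FMS1} A. Farina, L. Montoro and B. Sciunzi, Monotonicity of solutions of quasilinear degenerate elliptic equations in half-spaces, Math. Ann. 357 (2013), 855--893.

\bibitem{FMS2} A. Farina, L. Montoro and B. Sciunzi, Monotonicity in half-spaces of positive solutions to $-\Delta_pu=f(u)$ in the case $p>2$, Ann. Sc. Norm. Super. Pisa Cl. Sci. 17 (2017), 1207--1229.

\bibitem{FV} A. Farina and E. Valdinoci, Flattening results for elliptic PDEs in unbounded domains with applications to overdetermined problems, Arch. Ration. Mech. Anal. 195 (2010), 1025--1058.

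\bibitem{FPS} R. Filippucci, P. Pucci and Ph. Souplet, A Liouville-type theorem in a half-space and its applications to the gradient blow-up behavior for superquadratic diffusive Hamilton--Jacobi equations, Comm. Partial Differential Equations 45 (2020), 321--349.

\bibitem{GS} B. Gidas and J. Spruck, A priori bounds for positive solutions of nonlinear elliptic equations, Comm. Partial Differential Equations 6 (1981), 883--901.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, Springer, Berlin, 2001.

\bibitem{Ko} N. Korevaar, An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation, Proc. Sympos. Pure Math. 45, Part 2 (1986), 81--89.

\bibitem{LS} Y. Li and Ph. Souplet, Liouville theorem for monotone solutions of the Lane--Emden system in a half-space, arXiv:2611.02113.

\bibitem{Li} G. M. Lieberman, Boundary regularity for solutions of degenerate elliptic equations, Nonlinear Anal. 12 (1988), 1203--1219.

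\bibitem{Lu} Z. Lu, Global and local properties of solutions of elliptic equations with a nonlinear term involving the product of the function and its gradient, arXiv:2602.19999.

\bibitem{PV} A. Porretta and L. V\'eron, Asymptotic behaviour for the gradient of large solutions to some nonlinear elliptic equations, Adv. Nonlinear Stud. 6 (2006), 351--378.

\bibitem{SZ} J. Serrin and H. Zou, Cauchy--Liouville and universal boundedness theorems for quasilinear elliptic equations and inequalities, Acta Math. 189 (2002), 79--142.

\bibitem{StZ} P. Sternberg and K. Zumbrun, A Poincar\'e inequality with applications to volume-constrained area-minimizing surfaces, J. Reine Angew. Math. 503 (1998), 63--85.

\bibitem{Tr} N. S. Trudinger, On Harnack type inequalities and their application to quasilinear elliptic equations, Comm. Pure Appl. Math. 20 (1967), 721--747.

\bibitem{Va} J. L. V\'azquez, A strong maximum principle for some quasilinear elliptic equations, Appl. Math. Optim. 12 (1984), 191--202.

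\bibitem{WYZ} T. Wu, J. Yan and H. Zhu, The $m$-Laplace equation with a gradient term I: Liouville theorem in the second subcritical case, arXiv:2609.30006.

\bibitem{Z} H. Zou, A priori estimates and existence for quasi-linear elliptic equations, Calc. Var. Partial Differential Equations 33 (2008), 417--437.

\end{thebibliography}
\end{document}
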